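\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bbk}{{\overline{\mathbf k}}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
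\newcommand{\fg}{{\mathfrak g}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Equidistribution speed on the projective plane]{Equidistribution speed of iterated preimages for endomorphisms of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hao--Ji and Okuyama proved that iterated preimages under a rational map of degree $d$ equidistribute with speed $O(nd^{-n})$. Okuyama asked for an analogue in higher dimension, where the known speed is $O(\la^{-n})$ for $\la<d$. We obtain the speed $O(n(\log n)^{1+\ep}d^{-n})$ for every holomorphic endomorphism of $\P^2$, for $\sC^2$ observables and all points outside the super-attracting curves and finitely many cycles. Neither the factor $n$ nor the exceptional curves can be removed. For H\"older continuous d.s.h.\ observables we obtain a polynomial multiple of $d^{-n}$, with explicit dependence on the point. The main step is a bound on the recurrence of critical curves, which rests on a theorem about the genus of their iterated preimages.
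\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a holomorphic endomorphism $f$ of $\P^k$ of algebraic degree $d\geq2$, with equilibrium measure $\mu$. By the work of Forn\ae ss--Sibony \cite{FS94}, Briend--Duval \cite{BD01} and Dinh--Sibony \cite{DS03}, the measures
$$\mu_{n,a}:=d^{-kn}(f^n)^*(\delta_a)$$
converge to $\mu$ for all $a$ outside a proper algebraic set. We study how fast they converge when $k=2$.

The best estimate known for all endomorphisms is due to Dinh--Sibony \cite{DS10}.

\begin{thm}\label{thm:ds}
For each $1<\la<d$ there is a proper algebraic set $E_\la\subset\P^k$ such that for $a\notin E_\la$ and every $\sC^2$ observable $\phi$,
$$|\langle\mu_{n,a}-\mu,\phi\rangle|\leq C(f,a,\la)\,\la^{-n}\|\phi\|_{\sC^2}.$$
\end{thm}

The set $E_\la$ may grow as $\la\to d$. Rates of the same form were proved for hypersurfaces by Taflin \cite{Taf11}, and for cycles of any dimension by Liu--Yang--You \cite{LYY26}.

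More is known for $k=1$. Improving on Drasin--Okuyama \cite{DO07}, Hao--Ji \cite{HJ26} and Okuyama \cite{Oku26} independently obtained the speed $O(nd^{-n})$ at every point that is not super-attracting periodic. Okuyama \cite[\S1.1]{Oku26} asked whether this estimate extends to higher dimension. We show that on $\P^2$ it does, up to a factor $(\log n)^{1+\ep}$, with {\bf no assumption on the map}.

From now on $k=2$. A \emph{critical curve} is an irreducible component of the critical set $\sC_f$. A \emph{super-attracting curve} is a member of a periodic cycle of curves that includes a critical curve. Let $\Pi_f$ be the union of the super-attracting curves. Let $\sS_f$ be the union of $\Pi_f$ and of the periodic points, of any period $p$, at which $f^p$ has local degree at least $d^p$. The set $\sS_f\setminus\Pi_f$ is finite (Section \ref{sec:prelim}), so $\sS_f$ is algebraic.

\begin{thm}\label{thm:main}
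Let $f$ be a holomorphic endomorphism of $\P^2$ of degree $d\geq2$, let $a\notin\sS_f$ and $\ep>0$. There is $C=C(f,a,\ep)$ such that for all $n\geq2$ and every $\sC^2$ observable $\phi:\P^2\to\R$,
$$|\langle\mu_{n,a}-\mu,\phi\rangle|\leq C\,n(\log n)^{1+\ep}\,d^{-n}\|\phi\|_{\sC^2}.$$
\end{thm}

At the cost of a larger power of $n$, we can treat the class of observables considered in \cite{HJ26} and make the dependence on $a$ explicit. A continuous function $\phi$ is \emph{d.s.h.} if $dd^c\phi=S^+-S^-$ for positive closed currents $S^\pm$. We write $\|dd^c\phi\|$ for the least possible mass of $S^++S^-$, and $\|\phi\|_\alpha$ for the $\alpha$-H\"older constant. We use the chordal distance, for which $\P^2$ has diameter $1$, and put $\dist(a,\emptyset)=1$.

\begin{thm}\label{thm:dsh}
Let $f$ be a holomorphic endomorphism of $\P^2$ of degree $d\geq2$ and let $0<\alpha\leq1$. There is $C=C(f,\alpha)$ such that for all $a\notin\sS_f$, $n\geq1$ and every $\alpha$-H\"older d.s.h.\ observable $\phi$,
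$$|\langle\mu_{n,a}-\mu,\phi\rangle|\leq C\Big[n+\log\frac1{\dist(a,\sS_f)}\Big]^{9}d^{-n}\,(\|\phi\|_\alpha+\|dd^c\phi\|).$$
\end{thm}

\medskip

The one-dimensional proofs depend on Przytycki's lemma \cite{Prz93} and its refinement by Denker--Przytycki--Urba\'nski \cite{DPU96}: a critical point that returns super-exponentially close to itself is trapped by an attracting cycle. This argument breaks down for a critical curve $\Ga$. The curve $f^l(\Ga)$ may have degree of order $d^l$, and if only a part of it comes close to $\Ga$, there is no trap. We control such partial returns by the following theorem. Here and below, \emph{genus} means geometric genus.

\begin{thm}\label{thm:genus}
Let $\Ga$ be a critical curve of a holomorphic endomorphism $f$ of $\P^2$ of degree $d\geq2$. If the degrees of the curves $f^l(\Ga)$, $l\geq0$, are unbounded, then for some $j\geq0$ every irreducible component of $f^{-j}(\Ga)$ has genus at least $2$.
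\end{thm}

The proof of Theorem \ref{thm:genus} combines arithmetic equidistribution, a normality theorem of Cartan, and the expansion of $\mu$. Together with Ahlfors' covering theory, it gives a version of Przytycki's lemma for all critical curves (Proposition \ref{prop:prz}). We then follow \cite{HJ26} in estimating the diameter of the pull-back of a ball. On $\P^2$ we cannot control every branch. We show that the uncontrolled ones are so few that an induction absorbs them.

\medskip

The next statement, which is elementary, shows that Theorem \ref{thm:main} is optimal up to the logarithmic factor and finitely many points.

\begin{thm}\label{thm:lower}
{\rm(1)} If $a\in\Pi_f$, there are a smooth observable $\phi$ and $p\geq1$ such that $\langle\mu_{pn,a}-\mu,\phi\rangle\geq2^nd^{-pn}$ for all $n\geq 1$.

{\rm(2)} For each $d\geq2$ there are $f$ of degree $d$, a point $a\notin\sS_f$ and a smooth observable $\phi$ such that $\langle\mu_{n,a}-\mu,\phi\rangle=nd^{-n}$ for all $n\geq1$.
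\end{thm}

We do not reach the exact order $O(nd^{-n})$, and our proof of Theorem \ref{thm:genus} is two-dimensional. So part of Okuyama's question remains.

\begin{que}
Can the factor $(\log n)^{1+\ep}$ be removed from Theorem \ref{thm:main}? For $k\geq3$, does every endomorphism of $\P^k$ have speed $n^{O(1)}d^{-n}$ outside a proper algebraic set?
\end{que}

\section{Preliminaries}\label{sec:prelim}

The letters $C$ and $c$ denote large and small positive constants that may change from line to line. Fix a Lipschitz constant $L\geq e$ for $f$. We normalize $dd^c\log|z|=\delta_0$ on $\C$. Let $\omega$ be the Fubini--Study form of mass $1$ and $T=\omega+dd^cg$ the Green current. The function $g$ is $\beta$-H\"older for some $\beta>0$, and $f^*T=f_*T=d\cdot T$, $\mu=T^2$. See \cite{DS10b} for background.

\subsection*{Potentials}
Let $\sP$ be the compact set of $T$-psh functions $v$, meaning that $v+g$ is $\omega$-psh, with $\int v\,d\mu=0$. It is preserved by the operator
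$$Pv(a):=d^{-1}\sum_{f(b)=a}v(b).$$
Preimages of points are always counted with multiplicity. We put $v_n:=P^nv$ and $M(v,x,t):=\sup_{B(x,e^{-t})}v$. Compactness and the three circles theorem give a constant $A$ such that, for $v\in\sP$ and $2\leq t\leq t'$,
\begin{equation}\label{eqn:circles}
v\leq A,\qquad -Ct\leq M(v,x,t)\leq C+\frac t{2t'}M(v,x,t').
\end{equation}
If $\phi-\int\phi\,d\mu=v^+-v^-$ with $v^\pm\in\sP$ continuous, then
\begin{equation}\label{eqn:reduce}
\langle\mu_{n,a}-\mu,\phi\rangle=d^{-n}\big(v_n^+(a)-v_n^-(a)\big).
\end{equation}
So our task is to bound $v_n(a)$ from below.

For a positive closed $(1,1)$-current $S$ on $B(x,2r)$, the Chern--Levine--Nirenberg inequality gives
\begin{equation}\label{eqn:cln}
(S\wedge T)(B(x,r))\leq Cr^{\beta-2}(S\wedge\omega)(B(x,2r)).
\end{equation}
If $S$ is defined on $\P^2$ and has mass $1$, then $(S\wedge\omega)(B(x,r))\leq Cr^2$. By \cite{DNS10}, Monge--Amp\`ere measures with H\"older potentials, such as $\mu$ and the restriction of $T$ to a Riemann surface, are \emph{moderate}. This means that for $u$ in a compact family of psh functions, the part of $\{u<-t\}$ in a fixed compact set has mass at most $Ce^{-ct}$. In particular $\mu$ charges no curve.

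\subsection*{Curves}
For an irreducible curve $\Ga$ put $\Ga_l:=f^l(\Ga)$. Let $h_\Ga$ be an equation of $\Ga$ whose Fubini--Study norm has maximum $1$, and put $\psi_\Ga:=-\log\|h_\Ga\|$. With constants depending on $\Ga$,
$$-\log\dist(x,\Ga)-C\leq\psi_\Ga(x)\leq C(1-\log\dist(x,\Ga)).$$
Define $u_\Ga\in\sP$ by $T+dd^cu_\Ga=[\Ga]/\deg\Ga$, and put $\mu_\Ga:=T\wedge[\Ga]/\deg\Ga$. Then
$$Pu_\Ga=u_{f(\Ga)},\qquad f_*\mu_\Ga=\mu_{f(\Ga)},\qquad |u_\Ga+\psi_\Ga/\deg\Ga|\leq C(f).$$
We call $\Ga$ \emph{bounded} or \emph{unbounded} according as the sequence $\deg\Ga_l$ is bounded or not.

Let $\psi_\Pi$ be the sum of the $\psi_E$ over the components $E$ of $\Pi_f$. If $p$ is a common period of these, then $(f^p)^*\Pi_f\geq2\Pi_f$, so
\begin{equation}\label{eqn:super}
\psi_\Pi\circ f^p\geq2\psi_\Pi-C.
\end{equation}

\subsection*{Multiplicities}
Let $\kappa_{-n}(y)$ be the largest local degree of $f^n$ at a point of $f^{-n}(y)$. Fix $1<\la\leq d^{1/50}$. By \cite{Din09} and \cite[\S3]{DS10}, the set $\sE':=\{\lim\kappa_{-n}^{1/n}\geq\la\}$ is a proper algebraic set with $f(\sE')=\sE'$, and $\kappa_{-p_0}<\la^{p_0}$ outside $\sE'$ for some $p_0\geq1$. Put
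$$\sE:=\sE'\cup\Pi_f\supset\sS_f.$$
The curves in $\sE'$ are periodic. If $y$ is a very general point of a periodic curve not in $\Pi_f$, each backward orbit of $y$ meets each critical curve at most once, so $y\notin\sE'$. Hence $\sE\setminus\Pi_f$ is finite. Each of its points has a preimage in it, so it is a union of cycles.

\section{Proof of Theorem \ref{thm:genus}}\label{sec:genus}

Suppose that the theorem fails for an unbounded critical curve $\Ga$. The genus does not increase under $f$, so K\"onig's lemma gives irreducible curves $D_j$ of genus at most $1$ with
$$D_0=\Ga,\qquad f(D_{j+1})=D_j.$$
As $\Ga$ is not preperiodic, the curves $D_j$ ($j\geq0$) and $\Ga_l$ ($l\geq1$) are all distinct.

We shall see that the $D_j$ consist mostly of discs of definite size. The folding of $D_j$ under iteration makes these discs pass through given points or be tangent to given curves, and this forces nearby discs to intersect. On the other hand, the expansion of $\mu$ produces nearby discs that do not intersect.

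\subsection{Equidistribution of the curves}

\begin{lem}
The degrees $\delta_j:=\deg D_j$ are unbounded.
\end{lem}
\begin{proof}
Suppose $\delta_j\leq\delta$ for all $j$. Let $Z_n$ be the set of nonconstant forms $h$ of degree at most $\delta$, up to scalars, such that $f^i(\{h=0\})$ lies in a curve of degree $\delta$ for each $i\leq n$. For forms $h'$ of degree $\delta$, the condition that $h$ divides $(h'\circ f^i)^\delta$ is Zariski closed in $(h,h')$. So the $Z_n$ are Zariski closed. They decrease, hence stabilize. Since $D_n\in Z_n$, for large $n$ all forward images of $D_n$ have degree at most $\delta$. Then $\Ga$ is bounded, a contradiction.
\end{proof}

Thus the set $J$ of indices $j$ with $\delta_j=\max_{i\leq j}\delta_i$ is infinite. Let $\bk\subset\C$ be a finitely generated field over which $f$ and $\Ga$ are defined. The $D_j$ are defined over the countable field $\bbk$. Let $\sD_j$ be the union of the conjugates of $D_j$ over $\bk$, and let $X_j$ be its normalization. We view
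$$\nu_j:=T\wedge[\sD_j]/\deg\sD_j$$
as a probability measure on $\P^2$ or on $X_j$. The map $f$ induces a map $X_{j+1}\to X_j$, still denoted $f$, and $f_*\nu_{j+1}=\nu_j$.

Our hypotheses are algebraic, so we may change the embedding of $\bbk$ in $\C$.

\begin{lem}\label{lem:equi}
For a suitable embedding, and after replacing $J$ by an infinite subset, we have $\nu_{j+s}\to\mu$ as $j\to\infty$ in $J$, for every $s\geq0$.
\end{lem}
\begin{proof}
Write $\bk=\Q(B)$ with $B$ smooth and affine over $\Q$. Shrink $B$ so that for every $b\in B(\C)$ the specialization $f_b$ is an endomorphism of degree $d$ and $\Ga_b$ is a critical curve of $f_b$. The equation of $\sD_j$ divides $h_\Ga\circ f^j$, which specializes to a nonzero form at every $b$. By Gauss's lemma in the local rings of $B$, the curve $\sD_j$ extends to a family of effective cycles $\sD_{j,b}$, supported in $f_b^{-j}(\Ga_b)$ and defined over $\Q(b)$. The associated measures $\nu_{j,b}$ and $\mu_b$ are continuous in $b$, since the Green functions are.

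We claim that $\Ga_b$ is non-periodic for all $b$ in some nonempty Euclidean open set $U$. We may assume that some $\Ga_{b_0}$ is periodic, of period $p$. Choose more than $d^p(\deg\Ga)^2$ smooth points of $\Ga_{b_0}$ that form repelling cycles of $f_{b_0}^p|_{\Ga_{b_0}}$. Their other multiplier is $0$, so they are saddles, with stable manifolds transverse to $\Ga_{b_0}$. For $b$ near $b_0$ the saddles persist and their stable manifolds meet $\Ga_b$. If $\Ga_b$ is periodic, it therefore contains all of them. So does $f_b^p(\Ga_b)$, and B\'ezout's theorem gives $f^p_b(\Ga_b)=\Ga_b$. This equation defines a closed nowhere dense set, and the claim follows.

We use Yuan's equidistribution theorem for small subvarieties \cite[\S\S3.4--3.5]{Yua08} in the following form. Take an endomorphism of $\P^2$ over a number field, and a sequence of distinct irreducible curves whose normalized canonical heights tend to $0$. Then the averages of the measures $\mu_E$ over the Galois orbits of these curves converge to the equilibrium measure. For algebraic $b\in U$, the curves $f_b^{-j}(\Ga_b)$ have no common components, and the components of the $j$-th one have height $d^{-j}\hat h(\Ga_b)$. Hence $\nu_{j,b}\to\mu_b$.

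Fix a metric for the weak topology. For each $q\geq1$, consider the set of $b\in U$ for which some $j\geq q$ in $J$ satisfies $\dist(\nu_{j+s,b},\mu_b)<1/q$ for all $s\leq q$. It is open and dense in $U$. By Baire's theorem, some $b$ lies in all these sets and on no proper $\Q$-subvariety of $B$. It defines an embedding of $\bk$, which we extend to $\bbk$.
\end{proof}

\subsection{Plaques}
We work in the chart $\C^2$, with coordinates $(z,w)$ and the Euclidean metric. A \emph{plaque} of size $r$ centered at $y$ is a holomorphic graph through $y$, of slope at most $1$, over the disc of radius $r$ about $y$ in its tangent line. The plaques of size $r$ with $\|y\|\leq1/r$ form a compact space $\sG_r$ for locally uniform convergence, on which we fix a metric. A plaque in $\sG_r$ is determined by its germ at the center. We write $\theta\Delta$ for the part of $\Delta$ over the disc of radius $\theta r$.

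A point $x\in X_i$ is \emph{regular} if some neighborhood of $x$ in $X_i$ maps isomorphically onto a plaque $\Delta_x\in\sG_r$ centered at the image of $x$. We identify $\Delta_x$ with this neighborhood. Put $\eta:=1/200$. The next lemma uses the method of \cite{BLS93,Duj04}.

\begin{lem}\label{lem:plaques}
For small $r$ the following holds. For every $s\geq0$ and all large $j\in J$, the regular points have $\nu_{j+s}$-mass greater than $1-\eta$.
\end{lem}
\begin{proof}
Choose $R$ such that the bidisc $\{|z|,|w|<R\}$ has $\mu$-mass greater than $1-\eta/2$. Let $X$ be a component of $X_{j+s}$. Its degree is $\delta\geq d^{-s}\delta_j>1$. The meromorphic functions $z,w$ on $X$ have degree at most $\delta$, and at most $2\delta$ ramification points since the genus is at most $1$.

Cover $\{|z|\leq R\}$ by discs $V$ of radius $\rho$ such that the discs $4V$ have bounded overlap. Call a component of $z^{-1}(4V)\subset X$ \emph{bad} if its degree over $4V$ exceeds $1$, or if $w$ has spherical area more than $a_0$ on it. We choose $a_0=a_0(R)$ so small that, on any other component, $|w|\leq R$ at one point over $V$ implies $|w|\leq R+1$ over $3V$. Such a point is regular if $r$ is small in terms of $\rho$ and $R$. A component of degree $k$ contains at least $k-1$ ramification points. So the total degree of the bad components, summed over $V$, is at most $C\delta$. Make the same construction for $w$, with discs $V'$.

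Let $X_{V,V'}$ be the set of points of $X$ over $2V\times2V'$ that lie in bad components for both $(z,V)$ and $(w,V')$. It defines a closed positive current in $2V\times2V'$. The sum of the areas of all $X_{V,V'}$ is at most $C\rho^2\delta$. By \eqref{eqn:cln}, the non-regular points in the bidisc have $T$-mass at most $C\rho^\beta\delta$. Take $\rho$ small and apply Lemma \ref{lem:equi}.
\end{proof}

By Briend--Duval \cite{BD99}, along almost every backward orbit in the natural extension of $\mu$, all inverse branches are defined on a common ball and contract exponentially. Let $O_s$ be the open set of $x\in\P^2$ for which $f^s$ has an inverse branch near $\overline B(f^s(x),3r)$ that sends $f^s(x)$ to $x$ and has image of diameter less than $e^{-\chi s}$. We fix $\chi>0$ and $r>0$ so that Lemma \ref{lem:plaques} holds and
\begin{equation}\label{eqn:BD}
\mu(O_s)>1-\eta\quad\text{for all large }s.
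\end{equation}

If $\theta\leq1/10$ and $\theta\Delta_x$ meets $\theta\Delta_{x'}$ in $X_i$, then $x'\in3\theta\Delta_x$. This has two consequences, both uniform in $i$.
\begin{itemize}
\item[(a)] The regular points $x$ with $\int_{\theta\Delta_x}T\leq\tau$ have $\nu_i$-mass at most $C_\theta\tau$. Indeed, take a maximal family of them with the $\frac\theta3\Delta_x$ disjoint in $X_i$. By area it has at most $C_\theta\deg\sD_i$ members, and the corresponding $\theta\Delta_x$ cover the set in question.
\item[(b)] The regular points $x$ for which $\frac1{10}\Delta_x$ contains a given point of $X_i$ form a set of $T$-mass at most $C$.
\end{itemize}

\subsection{Anchored plaques}

\begin{lem}\label{lem:cartan}
There are $k_0$, $C_0$, $\rho>0$ and a compact set $K_0$, whose interior has $\mu$-mass greater than $1-\eta$, with the following property. Every holomorphic map $\gamma:\D\to\P^2\setminus(D_0\cup\dots\cup D_{k_0})$ with $\gamma(0)\in K_0$ satisfies $\int_{\rho\D}\gamma^*T\leq C_0$.
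\end{lem}
\begin{proof}
We use Cartan's theorem \cite{Car28}, \cite[Ch.~VIII]{Lan87}. Given a sequence of tuples $(f_1,\dots,f_q)$ of zero-free holomorphic functions on $\D$ with sum $0$, there are a subsequence, a set of indices $I$ and $i_0\in I$ such that the $f_i/f_{i_0}$, $i\in I$, are locally uniformly bounded and their sum tends to $0$.

Any four of the curves $D_i$ support the divisors of three rational functions $R_1,R_2,R_3$ that are multiplicatively independent modulo constants. Take a polynomial relation $\sum c_\alpha R^\alpha=0$ among them with the fewest terms. No nonempty proper subsum vanishes identically. Consider discs $\gamma$ avoiding the four curves, with $\gamma(0)$ in a compact set that avoids these curves and the zeros of the subsums. In Cartan's theorem $I$ must then be the full set of indices. So for the nonconstant function $F:=R^{\alpha-\alpha'}$ given by two of the terms, the family $F\circ\gamma$ is normal.

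Repeat this with four curves $D_i$ on which $F$ is nonconstant; they exist because $\delta_i$ is unbounded. The resulting function $F'$ vanishes on one of them, so $F$ and $F'$ are algebraically independent. Hence $(F,F')$ is a local biholomorphism outside a curve. Choose $K_0$ in the complement of all the curves mentioned. For $\gamma(0)\in K_0$ the maps $(F,F')\circ\gamma$ are equicontinuous at $0$, and therefore so are the maps $\gamma$. The bound follows, since $T$ has bounded local potentials.
\end{proof}

By (a) we can fix $t\geq0$ such that, for every $i$, the inequality
\begin{equation}\label{eqn:mass}
d^t\int_{\frac\rho{10}\Delta_x}T>C_0
\end{equation}
holds for all regular $x\in X_i$ outside a set of $\nu_i$-mass $\eta$. Push forward the regular part of $\nu_{j+t}$ to $\sG_r$ by $x\mapsto\Delta_x$. After shrinking $J$, these measures converge to a measure $\fm$. The distribution of the centers under $\fm$ is at most $\mu$. So $\fm$-almost no plaque lies in a curve defined over $\bbk$.

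We call $\Delta\in\sG_r$ \emph{anchored} if the closure of $\frac1{10}\Delta$ contains either a $\bbk$-point, or a point at which $\Delta$ is tangent to a $\bbk$-curve that is smooth there and does not contain $\Delta$.

\begin{prop}\label{prop:anchor}
The anchored plaques have $\fm$-mass at least $1-4\eta$.
\end{prop}
\begin{proof}
Fix $m>k_0$. For large $j\in J$, the map $f^m:X_j\to X_{j-m}$ has degree
$$e=d^m\delta_j/\delta_{j-m}\in[d^m,d^{2m}]$$
on each component $X$ of $X_j$, and $f^m|_X$ has at most $2e$ critical values. For regular $x\in X_{j+t}$, let $\gamma:\D\to\frac1{10}\Delta_x$ be the graph parametrization, and let $X$ be the component containing $f^t(x)$. Since $\delta_{j+t}\to\infty$, (b) shows that $f^{t+m}\circ\gamma$ avoids those critical values, except for $x$ in a set of mass $o(1)$. It then has $e$ distinct lifts $\gamma_1,\dots,\gamma_e:\D\to X$ under $f^m$. They are also distinct as maps to $\P^2$, and $\gamma_i^*T=d^t\gamma^*T$.

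The measure $\nu_j|_X$ is a pull-back under $f^m|_X$. So if $x$ has law $\nu_{j+t}$, a uniformly chosen point in the fiber of $f^m|_X$ through $f^t(x)$ has law $\nu_j$. By Markov's inequality, at least half of the $\gamma_i(0)$ lie in $K_0$, except for $x$ in a set of mass $2\eta$. By \eqref{eqn:mass} and Lemma \ref{lem:cartan} we conclude:
\begin{itemize}
\item[$(*)$] for a set of $x$ of mass $1-4\eta-o(1)$, at least $d^m/2$ of the lifts $\gamma_i$ meet $D_0\cup\dots\cup D_{k_0}$.
\end{itemize}
Let $\sA_m$ be the closed set of cluster points of these plaques as $j\to\infty$. Then $\fm(\sA_m)\geq1-4\eta$.

Let $\Delta\in\sA_m$ be a plaque that is not anchored and lies in no $\bbk$-curve. Write it as a limit of plaques in $(*)$, with parametrizations $\gamma^{(j)}\to\gamma$ near $\overline\D$. After extraction, for $i\leq\lceil d^m/2\rceil$ we have $\gamma^{(j)}_i(\zeta^{(j)}_i)\in D_{k(i)}$, where $k(i)\leq k_0$ and $\zeta^{(j)}_i\to\zeta_i\in\overline\D$, and these points converge to some $b_i\in D_{k(i)}$.

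The point $y_i:=f^{t+m}(\gamma(\zeta_i))=f^m(b_i)$ is not defined over $\bbk$. So $\Ga_{m-k(i)}$ is the only irreducible $\bbk$-curve through it. Moreover, $f^m$ has the form $(u,v)\mapsto(u,v^\kappa)$ in local coordinates at $b_i$ and $y_i$, in which $\Ga_{m-k(i)}$ is the first axis. Here $2\leq\kappa\leq C$ with $C$ independent of $m$, because the orbit of $D_{k(i)}$ contains $\Ga$ and contains each critical curve at most once. Hence a local equation of $\Ga_{m-k(i)}$, composed with $f^{t+m}\circ\gamma^{(j)}$, has a multiple zero at $\zeta_i^{(j)}$. In the limit the same holds for $f^{t+m}\circ\gamma$ at $\zeta_i$.

If $f^{t+m}$ were a local biholomorphism at $\gamma(\zeta_i)$, then $\Delta$ would be tangent to $f^{-t-m}(\Ga_{m-k(i)})$ at a smooth point, and so anchored. Thus $f^l(\gamma(\zeta_i))$ lies on a critical curve $\Ga'$ for some $l<t+m$. This gives $f^{t+m-l}(\Ga')=f^{m-k(i)}(\Ga)$. As $\Ga$ is not preperiodic, the difference $t+k(i)-l$ of the two exponents is determined by $\Ga'$. So $l$ is bounded independently of $m$. All the points $\gamma(\zeta_i)$ therefore lie on a $\bbk$-curve $H$ that does not depend on $m$.

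We now count the $\zeta_i$. Near a given parameter, at most $\kappa$ distinct lifts can pass close to a given $b_i$. The number of points of $D_k$ over a given $y_i\in\Ga_{m-k}$ is $d^m\delta_k/\deg\Ga_{m-k}\leq Cd^m/\deg\Ga_m$. So there are at least $c\deg\Ga_m$ distinct $\zeta_i$.

Since $\gamma(\overline\D)\cap H$ is finite, $\Delta$ cannot lie in $\sA_m$ when $\deg\Ga_m$ is large. Take a sequence of $m$ with $\deg\Ga_m\to\infty$. Along it, $\limsup\sA_m$ has mass at least $1-4\eta$, and almost every plaque in it is anchored.
\end{proof}

\begin{lem}\label{lem:meet}
There are a compact set $\sK\subset\sG_r$ with $\fm(\sK)>1-5\eta$ and $\eta_0>0$ such that $\frac12\Delta_1$ meets $\frac12\Delta_2$ whenever $\Delta_1,\Delta_2\in\sK$ are at distance less than $\eta_0$.
\end{lem}
\begin{proof}
We divide the anchored plaques into countably many Borel classes. For an anchor of the first kind we record the $\bbk$-point. For an anchor of the second kind we record the curve $E$, an ordering of the coordinates, a rational bidisc $V\times V'$ about the anchor and an integer $q\geq2$, subject to the following conditions. The closed bidisc avoids the boundary of $\frac12\Delta$. In it, $\frac12\Delta$ and $E$ are graphs of functions $\varphi,\varphi_E:\overline V\to V'$. The difference $\varphi-\varphi_E$ has a single zero in $\overline V$, which is interior and of order $q$. Thus $\varphi-\varphi_E=u^q$.

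If two plaques in the class of $\Delta$ are close enough to $\Delta$, their halves meet. This is clear for the first kind. For the second, write $\varphi_i-\varphi_E=u_i^q$ with $u_1,u_2$ close to $u$ on $\partial V$. By Rouch\'e's theorem $u_1-\xi u_2$ has a zero in $V$, where $\xi\neq1$ is a $q$-th root of unity. At this zero $\varphi_1=\varphi_2$.

Let $\sK$ be a finite union of disjoint compact subsets of classes, with $\fm(\sK)>1-5\eta$. These subsets are at positive distance from each other, so compactness gives $\eta_0$.
\end{proof}

\subsection{End of the proof}
We choose $s$ large, then $\theta>0$ small, then $j\in J$ large. Constants below are independent of $s,\theta,j$. Put $X:=X_{j+t+s}$, $\nu:=\nu_{j+t+s}$ and $\delta:=\deg\sD_{j+t+s}$. Call $x\in X$ \emph{good} if its image in $\P^2$ lies in $O_s$, and $f^s(x)$ is regular with plaque at distance less than $\theta$ from $\sK$. By \eqref{eqn:BD} and Lemma \ref{lem:meet}, the good points have $\nu$-mass greater than $1-6\eta$.

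\medskip

{\bf Step 1: two close graphs.} There is $r'=r'(r)>0$ such that, after possibly exchanging $z$ and $w$, the following holds for a set of $x\in X$ of $\nu$-mass at least $1/3$: a neighborhood of $x$ is the graph of a function bounded by $2/r$ on the disc of radius $4r'$ about $z(x)$. Take a finite smooth partition of unity $(\chi_Q)$ on $\{|z|\leq1/r\}$, subordinate to discs $Q$ of radius $r'$.

A \emph{piece} is an open subset of $X$ that is the graph of a function bounded by $2/r$ on some $3Q$. Its \emph{weight} is its mass for $\chi_QT$. The total weight is at least $\delta/3$, and there are at most $\delta$ pieces for each $Q$. Discard the pieces in which good points carry less than $3/4$ of the weight; their total weight is at most $24\eta\delta<\delta/6$. Discard also the pieces of weight less than a small constant $c_0$. For some $Q$, the remaining pieces have total weight at least $c\delta$.

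By truncating Taylor series, we can cover the holomorphic functions bounded by $2/r$ on $3Q$ by $e^{Cs^4}$ sets of diameter $e^{-s^2}$ for the supremum norm on $2Q$. One of these sets contains remaining pieces of total weight at least $e^{-Cs^4}\delta$. On the other hand $\mu$ is moderate, so each tube $\{z\in\overline Q,\ |w-\varphi(z)|\leq2e^{-s^5}\}$ about such a function has $\mu$-mass at most $Ce^{-cs^5}$. By Lemma \ref{lem:equi} and compactness, the same bound holds for $\nu$ and the tubes of half this radius. So there are two remaining pieces, graphs of $\varphi_1$ and $\varphi_2$, such that $W:=\varphi_1-\varphi_2$ satisfies
\begin{equation}\label{eqn:W}
e^{-s^5}\leq\sup_Q|W|\leq\sup_{2Q}|W|\leq e^{-s^2}.
\end{equation}

\medskip

{\bf Step 2: pairs of good points.} Let $\sigma_i$ be the measure $T$ on the graph of $\varphi_i$, projected to the $z$-plane. The potentials of $\sigma_1$ and $\sigma_2$ on $2Q$ are uniformly $\beta$-H\"older and differ by at most $Ce^{-\beta s^2}$. Let $Z_i\subset Q$ be the projection of the good points of the $i$-th piece. Let $Z$ be the set of points of $Z_1$ within distance $e^{-s^{3/2}}$ of $Z_2$.

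There is a cut-off function of $\sC^2$ norm $O(e^{2s^{3/2}})$, equal to $1$ on $Z_2$ and supported in that neighborhood of $Z_2$. Testing $\sigma_1-\sigma_2$ against $\chi_Q$ and against its product with this cut-off, we see that the neighborhood carries a fraction at least $3/4-o(1)$ of $\chi_Q\sigma_1$. So does $Z_1$. Hence
\begin{equation}\label{eqn:Z}
\sigma_1(Z)\geq c_0/3.
\end{equation}

\medskip

{\bf Step 3: $W$ almost vanishes near each point of $Z$.} Let $x_1,x_2$ be good points of the two pieces with $z(x_1)\in Z$ and $|z(x_1)-z(x_2)|\leq e^{-s^{3/2}}$. Put $y_i:=f^s(x_i)$, and let $\iota$ be the inverse branch given by $x_1\in O_s$. Since $L^se^{-s^{3/2}}\to0$, it is defined on both plaques $\Delta_{y_i}$ and $\iota(y_2)=x_2$. By analytic continuation, $\iota(\Delta_{y_i})$ lies in the graph of $\varphi_i$.

Consider the map $\Delta_{y_1}\to X_{j+t}$ that applies $\iota$, moves vertically to the second piece, and applies $f^s$. It moves points of $\P^2$ by at most $CL^se^{-s^2}$, and sends $y_1$ into $\Delta_{y_2}$, near its center. By connectedness it sends $\frac12\Delta_{y_1}$ into $\Delta_{y_2}$. As $\sG_r$ is compact and plaques are determined by their germs, $\Delta_{y_1}$ and $\Delta_{y_2}$ are at distance less than $\eta_0/2$ when $s$ is large.

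By Lemma \ref{lem:meet}, they are $\theta$-close to two plaques whose halves meet. Apply $\iota$. If $\theta$ is small enough in terms of $s$, we get a point $\zeta$ with
$$|\zeta-z(x_1)|\leq Ce^{-\chi s},\qquad |W(\zeta)|\leq e^{-s^7}.$$

By \eqref{eqn:W} and the Poisson--Jensen formula, $W$ has at most $Cs^5$ zeros in $\frac52Q$, and $\log|W|\geq-Cs^6$ at the points of $2Q$ at distance at least $e^{-\chi s}$ from them. So $Z$ is covered by $Cs^5$ discs of radius $Ce^{-\chi s}$, and $\sigma_1(Z)\leq Cs^5e^{-\beta\chi s}$. This contradicts \eqref{eqn:Z} and proves Theorem \ref{thm:genus}. \qed

\section{Przytycki's lemma for critical curves}

Przytycki's lemma \cite{Prz93} says that $\dist(c,f^l(c))\geq e^{-Cl}$ for a critical point $c$ in the Julia set of a rational map. In this section we prove the following analogue.

\begin{prop}\label{prop:prz}
For every non-periodic critical curve $\Ga$ there is $C$ such that $\sup_\Ga u_{\Ga_l}\geq-Cl$ for all $l\geq1$.
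\end{prop}

We first need a quantitative counterpart of Duval's theorem \cite{Duv06} that an Ahlfors current can charge only rational or elliptic curves.

\begin{lem}\label{lem:ahlfors}
Let $D\subset\P^2$ be an irreducible curve of genus at least $2$. There is $C$ with the following property. Let $X$ be a compact Riemann surface of genus $\fg$, and let $\gamma:X\to\P^2$ be holomorphic of degree $\delta:=\int\gamma^*\omega>0$, with image not in $D$. Then
$$(\gamma^*T)(\{\psi_D\circ\gamma>t\})\leq C(\delta/t+\fg)\qquad(t\geq1).$$
\end{lem}
\begin{proof}
We may assume that $t$ is large. Blow up $\P^2$ over $\Sing D$ so that the strict transform $\tilde D=\{\tilde h=0\}$ is smooth. The lift $\tilde\gamma$ has area at most $C\delta$ for a fixed K\"ahler form. Put $\psi:=-\log\|\tilde h\|\circ\tilde\gamma$ and $\Omega_t:=\{\psi>t\}$. By the Poincar\'e--Lelong formula, $\int_{\partial\Omega_t}|d\psi|\leq C\delta$ for regular values $t$. So
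\begin{equation}\label{eqn:flux}
\int_{\{t<\psi<2t\}}|d\psi|^2\leq C\delta t,\qquad\int_{\Omega_t}e^{-2\psi}|d\psi|^2\leq C\delta e^{-2t}.
\end{equation}

Let $\pi$ be a smooth retraction of a neighborhood of $\tilde D$ onto $\tilde D$, whose differential is complex linear along $\tilde D$. Give $\tilde D$ its hyperbolic metric, with area form $\alpha$. Put $\Phi:=\pi\circ\tilde\gamma$ and $I(t):=\int_{\Omega_t}|d\Phi|^2$, and let $\ell(t)$ be the length of $\Phi|_{\partial\Omega_t}$. We have the following form of Ahlfors' inequality \cite{Ahl35}:
\begin{equation}\label{eqn:ahl}
\int_{\Omega_t}\Phi^*\alpha\leq C(\ell(t)+\fg).
\end{equation}
To see this, cap off each boundary loop shorter than the injectivity radius by a disc of area at most $C$ times its length. At most $C\ell(t)$ boundary loops remain. Spherical components contribute $0$. The other components can be cut into $O(\fg+\ell(t))$ triangles. Lift each triangle to the hyperbolic plane and replace its sides by geodesics. A geodesic triangle has area at most $\pi$, and the corrections along interior sides cancel. The corrections along the boundary are $O(\ell(t))$, since the hyperbolic area form has a bounded primitive. This proves \eqref{eqn:ahl}.

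Since $|\bar\partial\Phi|\leq Ce^{-t}|d\tilde\gamma|$ on $\Omega_t$, we get $I(t)\leq C(\ell(t)+\fg+\delta e^{-2t})$. Average this over $[t,2t]$. The coarea formula, the Cauchy--Schwarz inequality and \eqref{eqn:flux} give
$$I(2t)\leq C\big(\sqrt{I(t)\,\delta/t}+\fg+\delta e^{-2t}\big).$$
Starting from $I(t_0)\leq C\delta$, induction gives $I(t)\leq C(\delta/t+\fg)$. On $\Omega_t$ we have $|d\tilde\gamma|^2\leq C(|d\Phi|^2+e^{-2\psi}|d\psi|^2)$, so the area of $\Omega_t$ satisfies the same bound.

Where $\psi_D\circ\gamma>t$, either $\psi>t/3$ or $\gamma$ is within $e^{-ct}$ of $\Sing D$. The second set has $\omega$-area at most $C\delta e^{-2ct}$. This proves the lemma with $\omega$ in place of $T$. Finally put $\vartheta:=(\min(\psi_D,2t)-\min(\psi_D,t))/t$. The measure $dd^c(\vartheta\circ\gamma)$ has total variation at most $C\delta/t$, and $g$ is bounded. So $\int\gamma^*(\vartheta T)\leq\int\gamma^*(\vartheta\omega)+C\delta/t$, which gives the result.
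\end{proof}

\begin{cor}\label{cor:tube}
Let $\Ga$ be an unbounded critical curve. For all $t\geq1$ and $l\geq0$,
$$\mu_{\Ga_l}(\{\psi_\Ga>t\})\leq C(1/t+d^{-l}),\qquad \big(d^{-l}f^l_*\omega\wedge T\big)(\{\psi_\Ga>t\})\leq C/t.$$
\end{cor}
\begin{proof}
Take $j$ from Theorem \ref{thm:genus}. Up to a bounded term, $\psi_\Ga\circ f^j$ is a linear combination of functions $\psi_D$ with $D$ of genus at least $2$. For $l\geq j$, apply Lemma \ref{lem:ahlfors} to $f^{l-j}$ on the normalization of $\Ga$, and on each line; recall that $\omega$ is an average of lines. For $l<j$, the first bound is trivial, and the second holds since $\psi_\Ga\circ f^l$ is integrable for $\omega\wedge T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prz}]
Since $\Ga_l\neq\Ga$, it suffices to treat large $l$.

\medskip

{\bf Case 1: $\Ga$ is unbounded.} By Corollary \ref{cor:tube}, $\inf_\Ga\psi_\Ga\circ f^l\leq C$. So the $T$-subharmonic functions $d^{-l}u_\Ga\circ f^l$ on the normalization of $\Ga$ lie in a compact family. As $\mu_\Ga$ is moderate, $\mu_{\Ga_l}(\{\psi_\Ga>t\})\leq C\exp(-ctd^{-l})$. Use this for $t\geq Cld^l$, and Corollary \ref{cor:tube} for smaller $t$. We obtain $\int\psi_\Ga\,d\mu_{\Ga_l}\leq Cl$.

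Put $u^t:=\max(u_\Ga,-t)$. Integration by parts gives
$$\int u^t\,d\mu_{\Ga_l}-\int u^t\,d\mu=\int u_{\Ga_l}\,(T+dd^cu^t)\wedge T.$$
Let $t\to\infty$. By upper semicontinuity, $\int u_{\Ga_l}\,d\mu_\Ga\geq\int u_\Ga\,d\mu_{\Ga_l}\geq-Cl$.

\medskip

{\bf Case 2: $\Ga$ is bounded.} Here we run Przytycki's argument in a space of curves. Suppose that along a sequence $l\to\infty$ the number $\sup_\Ga\|h_{\Ga_l}\|$ is \emph{negligible}, that is, $o(e^{-Kl})$ for every $K$. Since the degrees are bounded, each point of $\Ga$ is then at negligible distance from $\Ga_l$.

Let $\delta:=\limsup\deg\Ga_n$. Fix $k\geq1$ such that $E:=\Ga_k$ has degree $\delta$ and $\deg\Ga_n\leq\delta$ for $n\geq k$. We may assume that the finite sets $f^{l-k}(\Sing E)$ converge. Choose points $z_1,\dots,z_q\in\Ga$ outside the limit, such that the $y_i:=f^k(z_i)$ impose independent conditions on forms of degree $\delta$, with solution space $\C h_E$. For $y_i'$ near $y_i$ there is a unique curve $E'$ of degree $\delta$ through the $y_i'$, and none of smaller degree. Moreover, in the projective space of curves of degree $\delta$,
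\begin{equation}\label{eqn:interp}
\dist(E',E'')\leq C\max_i\|h_{E''}(y_i')\|\quad\text{for every }E''.
\end{equation}

Choose $x_i\in E$ with $f^{l-k}(x_i)$ at negligible distance from $z_i$. Then $\dist(x_i,\Sing E)\geq e^{-Cl}$, so $\|dh_E(x_i)\|\geq e^{-Cl}$. Let $\sU$ be the closed ball of radius $e^{-Kl}$ about $E$, where $K$ is large; the constants $C$ do not depend on $K$. The implicit function theorem gives points $x_i(E')\in E'$ that are $e^{Cl}$-Lipschitz in $E'\in\sU$, with $x_i(E)=x_i$. Let $\Phi(E')$ be the curve of degree $\delta$ through the points $f^l(x_i(E'))$. Then $\dist(\Phi(E),E)$ is negligible, and $\dist(\Phi(E'),E)\leq e^{(C-K)l}$.

Since $\Ga$ is critical, $h_E\circ f^k$ vanishes to order at least $2$ along $\Ga$. So the differential of $h_{\Phi(E')}\circ f^k$ is at most $e^{(C-K)l}$ on a ball about $z_i$ containing all the points $f^{l-k}(x_i(E''))$, $E''\in\sU$. With \eqref{eqn:interp} this gives
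$$\dist(\Phi(E'),\Phi(E''))\leq e^{(C-K)l}\dist(E',E'').$$
Thus $\Phi$ is a contraction of $\sU$ into itself. By the choice of $k$, $\Phi^n(E)=f^{nl}(E)$ for all $n$. These curves converge to a curve invariant under $f^l$.

Fixing one such $l$, we see that the whole sequence $(\Ga_n)$ accumulates only on the orbit of one periodic curve. But $\Ga_{k+l}\to E$ along our sequence, so $E$ is periodic. Then there are only finitely many curves $\Ga_l$, and they differ from $\Ga$ for $l\geq1$. This contradicts our assumption.
\end{proof}

Give the normalization of $\Ga$ a smooth metric of diameter $1$. On it, $\sigma_l:=T+dd^cu_{\Ga_l}$ is a measure of mass $\deg\Ga$, supported over $\Ga\cap\Ga_l$. By the Riesz representation, Proposition \ref{prop:prz} implies
\begin{equation}\label{eqn:riesz}
u_{\Ga_l}(z)\geq-Cl+\int\log\dist(z,\zeta)\,d\sigma_l(\zeta).
\end{equation}

\begin{cor}\label{cor:bounded}
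Let $\Ga$ be a bounded non-periodic critical curve. There are $K,c>0$ such that, for $l\geq1$ and $s\geq Kl$, the inequalities $\psi_\Ga(x)>s$ and $\psi_\Ga(f^l(x))>s$ imply $\dist(f^l(x),\Ga\cap\Ga_l)\leq e^{-cs}$.
\end{cor}
\begin{proof}
The point $f^l(x)$ is within $e^{-cs}$ of some $z\in\Ga$, and within $L^le^{-cs}$ of $\Ga_l$. As $\deg\Ga_l$ is bounded, $u_{\Ga_l}(z)\leq-cs$ if $K$ is large. Now apply \eqref{eqn:riesz}.
\end{proof}

\section{Diameter of the pull-back of a ball}

Put $\psi_f(x):=-\log\dist(x,\sC_f)$. The first lemma is a variant of \cite[Lemma 3.4]{DPU96}.

\begin{lem}\label{lem:shrink}
For each $q$ there is $C_q$ with the following property. Let $\Sigma\geq1$, and suppose that $\sum_{i<l}(1+\psi_f(f^i(x)))\leq\Sigma$ after omitting at most $q$ terms. Then the component of $f^{-l}(B(f^l(x),e^{-C_q\Sigma}))$ containing $x$ lies in $B(x,e^{-\Sigma})$.
\end{lem}
\begin{proof}
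The component of $f^{-1}(B(f(y),e^{-t}))$ containing $y$ lies in $B(y,e^{-t'})$ with $t'=t/C-C$, by the \L ojasiewicz inequality. The Jacobian at $y$ is at least $e^{-C(1+\psi_f(y))}$. So by the inverse function theorem we may also take $t'=t-C(1+\psi_f(y))$, provided that $t\geq2C(1+\psi_f(y))$. Use the first bound at the omitted indices and the second at the others.
\end{proof}

A pair $(n,a)$, with $n\geq0$, is \emph{$N$-admissible} if
$$\dist(a,\sE)\geq L^ne^{-N}.$$
Then $n\leq N$. Since $f(\sE)=\sE$, the pair $(n-m,b)$ is also $N$-admissible for $m\leq n$ and $b\in f^{-m}(a)$. From now on $N$ is large.

\begin{lem}\label{lem:mult}
Let $(m,a)$ be $N$-admissible.
\begin{enumerate}
\item A set of diameter at most $e^{-CN}$ contains at most $C\la^m$ points of $f^{-m}(a)$.
\item For $t\geq N$, each component of $f^{-m}(B(a,e^{-C\la^mt}))$ has diameter less than $e^{-t}$.
\end{enumerate}
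\end{lem}
\begin{proof}
We apply \cite[Lemma 4.3 and Corollary 4.4]{DS10} to $f^{p_0}$. For $y,y'$ at distance at least $\rho$ from $\sE$, they give two facts. A set of diameter less than $c\rho^C$ contains at most $\la^{p_0}$ points of $f^{-p_0}(y)$. Each point of $f^{-p_0}(y')$ is within $C\rho^{-C}\dist(y,y')^{\la^{-p_0}}$ of $f^{-p_0}(y)$.

Take $\rho=e^{-N}/2$ and pull back in blocks of length $p_0$. The images of the set in (1) under $f^i$, $i\leq m$, have diameter less than $c\rho^C$, which gives (1). In (2), each block replaces a distance $e^{-s}$ by at most $\exp(-\la^{-p_0}s+CN)$. The remaining steps, fewer than $p_0$, divide the exponent by a constant. So for large $C$ the preimage of the ball is covered by $d^{2m}$ balls of radius $d^{-3t}e^{-t}$, and (2) follows.
\end{proof}

Let $(n,a)$ be $N$-admissible. The preimages of $a$ up to order $n$, repeated according to multiplicity, form a $d^2$-ary tree whose vertices of \emph{level} $m$ are the points of $f^{-m}(a)$. Fix an integer $m_*\geq0$ and a number $\tau$ with
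$$\la^{m_*}\leq N,\qquad\tau\geq N^2.$$
For a critical curve $\Ga$, a \emph{$\Ga$-hit} is a vertex of level greater than $m_*$ within distance $e^{-\tau}$ of $\Ga$. By admissibility, only non-periodic curves are hit. A vertex is \emph{stopped} if it is the first one on its branch that is a second hit of some critical curve. A vertex is \emph{live} if no proper ancestor is stopped.

\begin{prop}\label{prop:tree}
{\rm(1)} For a live vertex of level $m$, the component of $f^{-m}(B(a,e^{-CN^2\tau}))$ containing it has diameter at most $e^{-N\tau}$.

{\rm(2)} We have
$$\sum_{b\ \mathrm{stopped}}d^{-\operatorname{level}(b)}\leq C\big(N^6\tau^{-1}+N^3d^{-m_*}\big).$$
\end{prop}
\begin{proof}
The branch leading to a live vertex $b$ has at most $3d$ hits. Its other vertices of level greater than $m_*$ satisfy $\psi_f\leq\tau$. By Lemma \ref{lem:shrink}, if the ancestor $f^l(b)$ has level at least $m_*$, then
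\begin{equation}\label{eqn:live}
\text{the component of }f^{-l}(B(f^l(b),e^{-CN\tau}))\text{ at }b\text{ has diameter}\leq e^{-N\tau}.
\end{equation}
Lemma \ref{lem:mult}(2) handles the first $m_*$ levels, and (1) follows.

For (2), fix a non-periodic critical curve $\Ga$. Let $l\leq N$. Suppose that $k$ points of $f^{-l}(y)$ lie in components of $f^{-l}(B(y,e^{-t}))$ contained in the $2e^{-\tau}$-neighborhood of $\Ga$. We claim that
\begin{equation}\label{eqn:count}
M(u_{\Ga_l},y,t)\leq C-ckd^{-l}\tau.
\end{equation}
Put $\tilde u:=\max(u_\Ga,-\tau/(2\deg\Ga))$. Since $\mu$ is moderate, $\int\tilde u\,d\mu\leq Ce^{-c\tau}$, so $P^l\tilde u\leq A+Cd^le^{-c\tau}\leq C$. Every point of the ball has at least $k$ preimages at which $u_\Ga\leq\tilde u-c\tau$, and $u_\Ga\leq\tilde u$ at the others. As $P^lu_\Ga=u_{\Ga_l}$, the claim follows.

Let $H_m$ be the set of live $\Ga$-hits of level $m$. By (1), we can use \eqref{eqn:count} with $y=a$ and $t=CN^2\tau$. Comparing with the lower bound in \eqref{eqn:circles}, we get
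\begin{equation}\label{eqn:Hm}
\#H_m\leq CN^2d^m.
\end{equation}

Now fix $l\geq1$. For $b\in H_m$, let $k(b)$ be the number of its descendants in $H_{m+l}$. By \eqref{eqn:live}, we can use \eqref{eqn:count} with $y=b$ and $t=CN\tau$. The upper bound in \eqref{eqn:circles} then gives
$$M(u_{\Ga_l},b,\tau/2)\leq C-ck(b)d^{-l}\tau/N.$$
The ball $B(b,e^{-\tau/2})$ contains the image of a disc of radius $e^{-\tau}$ in the normalization of $\Ga$, centered at some point $z_b$. Averaging \eqref{eqn:riesz} over this disc, we get
$$ck(b)d^{-l}\tau/N\leq CN+\int\min\big(\tau,-\log\dist(z_b,\zeta)\big)\,d\sigma_l(\zeta).$$
By Lemma \ref{lem:mult}(1), for each $\zeta$ the integrand is at most $CN$ for all but $C\la^m$ vertices $b$. Summing over $b$ and using \eqref{eqn:Hm},
$$d^{-m-l}\sum_{b\in H_m}k(b)\leq CN^4\tau^{-1}+CN(\la/d)^m.$$
Every stopped vertex is counted by some $k(b)$. Summing over $l\leq N$, over $m_*<m\leq N$ and over $\Ga$ gives (2).
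\end{proof}

\section{Proof of Theorem \ref{thm:dsh}}

Put $m_0:=\lceil40\log_dN\rceil$. Since $\la\leq d^{1/50}$, we have $\la^{m_0}\leq CN^{4/5}$.

\begin{prop}\label{prop:poly}
Let $N$ be large and let $v\in\sP$ satisfy $\|v\|_\beta\leq e^{N^2}$. For every $N$-admissible pair $(n,a)$,
$$v_n(a)\geq-CN^9,\qquad M(v_n,a,N^{19})\leq v_n(a)+2.$$
\end{prop}
\begin{proof}
Let $V$ be the supremum of $A-v_n(a)$ over all $N$-admissible pairs. It is finite, as $v$ is bounded and $n\leq N$. Use Proposition \ref{prop:tree} with $m_*=m_0$ and $\tau\in\{N^7,N^{16}\}$.

Join $a$ to a point $a'$ by a path in $B(a,e^{-CN^2\tau})$. Lift the path successively by $f$, with multiplicities. This attaches to each vertex $b$ a path from $b$ to a point $b'$. We have
$$v_n(a')-v_n(a)=\sum_bd^{-m}\big(v_{n-m}(b')-v_{n-m}(b)\big),\qquad m=\operatorname{level}(b),$$
where $b$ runs over the stopped vertices and the other live vertices of level $n$. By Proposition \ref{prop:tree}(1), the latter contribute at most $d^ne^{N^2}e^{-\beta N\tau}\leq1$. At a stopped vertex the difference is at most $V$. So
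$$M(v_n,a,CN^2\tau)-v_n(a)\leq1+CN^6\tau^{-1}V.$$
For $\tau=N^7$, this and \eqref{eqn:circles} give $V\leq CN^9+CV/N$. Hence $V\leq CN^9$. Taking $\tau=N^{16}$ then gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dsh}]
Assume $\|\phi\|_\alpha+\|dd^c\phi\|\leq1$, and write $dd^c\phi=S^+-S^-$ with $S^\pm$ of mass $1$. Put $N:=N_0+n\log L-\log\dist(a,\sS_f)$, with $N_0=N_0(f,\alpha)$ large. Regularize $\phi$ and $S^\pm$ by averaging over automorphisms of $\P^2$ within distance $d^{-N/\alpha}$ of the identity, as in \cite[\S2]{DS10}. This changes $\phi$ by at most $Cd^{-N}$. The regularized currents have potentials $v^\pm\in\sP$ with $\|v^\pm\|_\beta\leq e^{CN}\leq e^{N^2}$. By \eqref{eqn:reduce}, it suffices to prove $v_n(a)\geq-CN^9$ for $v=v^\pm$.

Let $V'$ be the supremum of $A-v_i(y)$ over the pairs with $\dist(y,\sS_f)\geq L^ie^{-N}$. The set $F:=\sE\setminus\sS_f$ is a finite union of cycles. Let $p$ be a common period. The local degrees of $f^p$ on $F$ are at most $\theta d^p$ for some $\theta<1$. Choose $\rho>0$ such that, if $\dist(y,F)<\rho$, all but at most $\theta d^p$ points of $f^{-p}(y)$ are at distance at least $\rho$ from $F$.

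If $\dist(y,F)\geq\rho$, the pair $(i,y)$ is $(N+C)$-admissible, and Proposition \ref{prop:poly} applies. If $i<p$, then $|v_i|\leq d^p\|v\|_\infty\leq CN^2$ by \eqref{eqn:circles}. Otherwise we use $v_i=P^pv_{i-p}$. Altogether $V'\leq CN^9+\theta V'$, so $V'\leq CN^9$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Proposition \ref{prop:poly} allows us to ignore all scales below $e^{-N^{19}}$. We now estimate the remaining scales on average. Put
$$N':=(\log N)^3,\qquad m_1:=\lceil4\log_dN'\rceil,$$
and choose $\la$ so close to $1$ that $\la^{m_1}\leq C(\log N)^\ep$.

\begin{prop}\label{prop:sharp}
Let $N$ be large, and let $v\in\sP$ satisfy $T+dd^cv\leq2\omega$ and $\|v\|_\beta\leq e^{N^2}$. Suppose that $n\geq m_0$, that $(n,a)$ is $N$-admissible and that $(m_0,a)$ is $N'$-admissible. Then
$$A-v_n(a)\leq CN(\log N)^{1+\ep}+\tfrac12V,$$
where $V$ is the maximum of $A-v_{n-m}(b)$ over $1\leq m\leq m_0$ and $b\in f^{-m}(a)$.
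\end{prop}
\begin{proof}
Take unitary affine coordinates $z\in\C^2$ centered at $a$, and put $t:=N^{19}$. Define
$$Y:=dd^c\max(\log\|z\|,-t)=\omega+dd^c\ell,$$
where $\ell:=\max(\log\|z\|,-t)-\frac12\log(1+\|z\|^2)$ takes values in $[-t-1,0]$. Put
$$Y_m:=d^{-m}(f^m)^*Y,\qquad S_i:=T+dd^cv_i,\qquad\fp:=S_0\wedge Y_n.$$
All these currents have continuous potentials, and $f^i_*\fp=S_i\wedge Y_{n-i}$.

The measure $Y^2$ is a probability measure on the sphere $\{\|z\|=e^{-t}\}$. By Proposition \ref{prop:poly} and integration by parts,
$$-v_n(a)\leq2-\int v_nY^2\leq C+\int(-\ell)\,S_n\wedge(\omega+Y).$$
We have $\int(-\ell)\,S_n\wedge\omega\leq C$. Let $B:=\{\|z\|<e^{-2N}\}$, and let $\Theta$ equal $\min(t,-\log\|z\|)-2N$ on $B$ and $0$ elsewhere. Then
\begin{equation}\label{eqn:start}
A-v_n(a)\leq CN+\int\Theta\circ f^n\,d\fp.
\end{equation}

\medskip

{\bf Step 1: the last $m_0$ iterates.} Apply Proposition \ref{prop:tree} to the $N'$-admissible pair $(m_0,a)$, with $m_*=m_1$ and some $\tau\in[N'^7,N'^7+1]$. The sum over the stopped vertices is at most $C/N'\leq1/2$. By Lemma \ref{lem:mult}(2), the components of $f^{-m}(B)$, $m\leq m_0$, have diameter at most $\exp(-N^{1/6})$. There are at most $N^C$ of them. So we can choose $\tau$ such that none contains a point at distance exactly $e^{-\tau}$ from a critical curve. The vertices of level $m$ in one component are then all stopped or all not stopped, and we may speak of stopped components.

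Let $U$ be a stopped component of level $m$, containing $k$ vertices. Let $G$ be a local potential of $T$ on $U$ with $|G|\leq C$. The function $\Psi:=(f^m|_U)_*(v_{n-m}+G)$ is psh on $B$. By the Lelong--Jensen formula, the set $\{x:f^{n-m}(x)\in U\}$ contributes to \eqref{eqn:start} the amount
$$d^{-m}\int_B\Theta\,dd^c\Psi\wedge Y\leq d^{-m}\big(\sup_B\Psi-\Psi(a)\big)\leq kd^{-m}(V+C).$$
So the stopped components together contribute at most $V/2+C$.

\medskip

{\bf Step 2: the other orbits.} For a non-periodic critical curve $\Ga$, let $\Sigma_\Ga(x)$ be the sum of the numbers $\min(t,\psi_\Ga(f^i(x)))$, $0\leq i<n-m_0$, with a largest one omitted. Put $\Sigma:=N+\sum_\Ga\Sigma_\Ga$. Suppose that $f^n(x)\in B$, and that for no $m\leq m_0$ does $f^{n-m}(x)$ lie in a stopped component of level $m$. We claim that
\begin{equation}\label{eqn:alt}
\Theta(f^n(x))\leq C\la^{m_1}\Sigma(x)\qquad\text{or}\qquad\dist(x,f^{-n}(a))\leq d^{-2N}.
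\end{equation}

We may assume $\Sigma(x)<t$, so that no term of any $\Sigma_\Ga(x)$ is truncated. By admissibility, $\psi_\Pi(f^i(x))\leq CN$ for $i\leq n$. Summing \eqref{eqn:super} along the orbit then gives $\sum_{i\leq n}\psi_\Pi(f^i(x))\leq CN$. Among the indices $n-m_0\leq i<n-m_1$, at most $3d$ correspond to hits. The others satisfy $\psi_f(f^i(x))\leq\tau$, and $m_0\tau\leq N$. Hence
$$\sum_{i<n-m_1}\big(1+\psi_f(f^i(x))\big)\leq C\Sigma(x)$$
after omitting at most $6d$ terms. If the first inequality in \eqref{eqn:alt} fails for a large enough $C$, then Lemma \ref{lem:mult}(2) puts $f^{n-m_1}(x)$ within $e^{-C'\Sigma(x)}$ of $f^{-m_1}(a)$, with $C'$ as large as we like. Lemma \ref{lem:shrink} then gives the second inequality.

Since $\fp\leq2\omega\wedge Y_n$, the set where the second inequality holds has mass at most $Cd^{2n}d^{-4N}\leq1/t$. So it remains to prove that
\begin{equation}\label{eqn:DPU}
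\int\Sigma_\Ga\,d\fp\leq CN\log N.
\end{equation}

\medskip

{\bf Step 3: proof of \eqref{eqn:DPU}.} We have $Y_m-T=d^{-m}dd^c((\ell-g)\circ f^m)$ and $td^{-m_0}\leq N^{-21}$. So for $i<n-m_0$ and any continuous d.s.h.\ function $\vartheta$,
\begin{equation}\label{eqn:compare}
\int\vartheta\circ f^i\,d\fp\leq\int\vartheta\,S_i\wedge T+CN^{-21}\|dd^c\vartheta\|.
\end{equation}

If $\Ga$ is unbounded, take $\vartheta=\min(t,\psi_\Ga)$, for which $\|dd^c\vartheta\|\leq C$. Since $S_i\leq2d^{-i}f^i_*\omega$, Corollary \ref{cor:tube} bounds the right side of \eqref{eqn:compare} by $C\log t$. Summing over $i$ gives \eqref{eqn:DPU}.

Now let $\Ga$ be bounded. We have $\Sigma_\Ga(x)=\int_0^tq(x,s)\,ds$, where $q(x,s)$ is the number of gaps between consecutive elements of $\{i<n-m_0:\psi_\Ga(f^i(x))>s\}$. Let $K$ be as in Corollary \ref{cor:bounded}. There are at most $\min(N,KN/s)$ gaps longer than $s/K$, and they contribute at most $CN\log N$.

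A gap of length $l\leq s/K$ ending at $i$ forces $f^i(x)$ to lie within $e^{-cs}$ of $\Ga\cap\Ga_l$, a set of bounded cardinality. The indicator of a small ball about $y$ has a continuous majorant $\vartheta\leq 1$, supported in the ball of triple radius, with $\|dd^c\vartheta\|\leq C$: take a difference of two truncations of $\log\dist(\cdot,y)$. By \eqref{eqn:cln} and \eqref{eqn:compare}, the event in question has $\fp$-mass at most $C(e^{-cs}+N^{-21})$. So the short gaps contribute at most
$$C\int_0^tN\min(N,s)\,(e^{-cs}+N^{-21})\,ds\leq CN.$$
This proves \eqref{eqn:DPU} and the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\|\phi\|_{\sC^2}$ is so small that $-\omega\leq dd^c\phi\leq\omega$. Up to additive constants, $v^+:=\phi-g$ and $v^-:=-g$ belong to $\sP$, and they satisfy the hypotheses of Proposition \ref{prop:sharp}. By \eqref{eqn:reduce}, it suffices to prove for $v=v^\pm$ and large $n$ that
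\begin{equation}\label{eqn:goal}
v_n(a)\geq-Cn(\log n)^{1+\ep}.
\end{equation}

First let $a\notin\sE$, and put $N:=2n\log L$. Apply Proposition \ref{prop:sharp} $k:=\lceil9\log_2N\rceil$ times, passing each time to a point that realizes $V$. Every point $b$ met in this way lies in $f^{-m}(a)$ with $m\leq km_0=O((\log N)^2)$. So for large $n$ we have $n-m\geq m_0$, the pair $(n-m,b)$ is $N$-admissible, and $(m_0,b)$ is $N'$-admissible. We bound the last term by Proposition \ref{prop:poly} and get
$$A-v_n(a)\leq CN(\log N)^{1+\ep}+2^{-k}CN^9.$$
This gives \eqref{eqn:goal}.

If $a\in\sE\setminus\sS_f$, then $a$ is periodic, of period $p$ say, and $f^p$ has local degree $\theta d^p$ at $a$ with $\theta<1$. The other points $b$ of $f^{-p}(a)$ lie outside $\sE$, and
$$v_n(a)=\theta\,v_{n-p}(a)+d^{-p}\sum_{b\neq a}v_{n-p}(b).$$
So \eqref{eqn:goal} follows from the first case by induction on $n$.
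\end{proof}

\section{Proof of Theorem \ref{thm:lower}}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
(1) By \eqref{eqn:super}, every orbit starting near $\Pi_f$ converges to $\Pi_f$. As $\mu$ is invariant and $\mu(\Pi_f)=0$, it vanishes on a neighborhood of $\Pi_f$. Let $\phi\geq0$ be smooth, supported in this neighborhood and equal to $1$ on $\Pi_f$.

Let $E$ be a component of $\Pi_f$ through $a$, of period $p$. The map $f^{pn}:E\to E$ has degree $d^{pn}$, and $(f^{pn})^*E\geq2^nE$. So at least $2^nd^{pn}$ points of $f^{-pn}(y)$ lie on $E$ when $y\in E$ is general. By continuity of the fibers this also holds for $y=a$. Hence $\langle\mu_{pn,a}-\mu,\phi\rangle\geq2^nd^{-pn}$.

(2) Put $R(z):=z^d+z/4$ and $f(z,w):=(R(z),w^d)$. The point $a:=(0,1)$ is fixed and not critical, so $a\notin\sS_f$. The sets $\{0<|z|<1/10\}$ and $\{|z|>10\}$ are forward invariant under $R$. So the Julia set of $R$ and the nonzero roots of $R^n$ lie in $\{1/10\leq|z|\leq10\}$. Let $\phi$ be smooth, equal to $-\log|z|/\log4$ on $\{1/10\leq|z|\leq10,\ |w|=1\}$ and to $0$ on $\{z=0\}$.

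The Green function of $R$ vanishes at $0$, so $\int\phi\,d\mu=0$. The polynomial $R^n(z)/z$ is monic with constant term $4^{-n}$, so the product of its roots has modulus $4^{-n}$. Therefore $\langle\mu_{n,a},\phi\rangle=d^{-2n}\cdot d^n\cdot n=nd^{-n}$.
\end{proof}

\end{document}
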